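\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{enumerate,float}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{fact}[theorem]{Fact}

\newcommand{\E}{\mathop{\mathbb{E}}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\yes}{\mathrm{yes}}
\newcommand{\no}{\mathrm{no}}
\newcommand{\fr}{\mathsf{f}}
\newcommand{\bk}{\mathsf{b}}
\newcommand{\hgt}{\mathrm{ht}}

\title{Local Approximation of Matchings and Vertex Covers:\\ Beyond the KMW Bound}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the number of communication rounds that a network needs in order to approximate its own
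maximum matching or minimum vertex cover. Kuhn, Moscibroda and Wattenhofer (PODC'04) proved that a
constant approximation ratio requires $\Omega(\sqrt{\log n/\log\log n})$ rounds on $n$-vertex
graphs. Stronger bounds have recently been found for maximal matching and maximal independent set,
but for the two approximation problems it remained open whether the KMW bound is optimal.

We show that it is not. Any randomized constant-factor approximation for either problem requires
$\Omega(\sqrt{\log n/\log\log\log n})$ rounds, even on bipartite graphs. More generally, the ratio
of an $r$-round algorithm is $\Omega(n^{c/r^2}/\log r)$ for an absolute constant $c>0$, where the
previous bound had $r$ in place of $\log r$.

Our hard instances contain many short cycles, which is necessary for any such improvement. The proof
also applies to quantum and non-signaling algorithms.
\end{abstract}

\section{Introduction}

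How far must a vertex see in order to take part in a large matching, or in a small vertex cover? We
consider this question in the LOCAL model \cite{Lin92}. The $n$ vertices of a graph are processors,
and in each round every processor may send an arbitrarily long message to each of its neighbors. At
the end, each vertex announces its own part of the solution.

The basic lower bound for this setting is due to Kuhn, Moscibroda and Wattenhofer
\cite{KMW04,KMW16} (see \cite{CL21} for a simplified proof). They showed that the approximation ratio
of an $r$-round algorithm is $\Omega(n^{c/r^2}/r)$, and that on graphs of maximum degree $\Delta$ a
constant ratio requires
\[
\Omega\left(\min\left\{\frac{\log\Delta}{\log\log\Delta},\
\sqrt{\frac{\log n}{\log\log n}}\right\}\right)
\]
rounds. The first term is matched by algorithms for both problems \cite{BCS17,BCGS17}. The status of
the second term has been much less clear. Davies-Peck \cite{Dav26} gave $(2+\varepsilon)$-approximation
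algorithms with $O(\log n/\log^2\log n)$ rounds, so some term that depends on $n$ must be present.
Khoury and Schild improved on the second term for two related symmetry-breaking problems, obtaining
$\Omega(\sqrt{\log n})$ for \emph{maximal} matching \cite{KS25} and $\Omega(\log n/\log\log n)$ for
maximal independent set \cite{KS26}. Neither result applies to constant-factor approximation, and the
complexity of vertex cover is raised as an open problem in \cite[Problem 3]{KS26}. In particular, it
was consistent with all known results that $O(\sqrt{\log n/\log\log n})$ rounds always suffice. We
rule this out.

\vspace{0.15in}
\noindent
{\bf Theorem:} Every (deterministic or randomized) LOCAL algorithm that approximates maximum matching
or minimum vertex cover within a constant factor on $n$-vertex bipartite graphs requires
$\Omega\big(\sqrt{\log n/\log\log\log n}\big)$ rounds.
\vspace{0.15in}

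The same bound holds for ratios up to $\mathrm{poly}(\log\log n)$, and we improve on the KMW bound
for every ratio $(\log n)^{o(1)}$. The full tradeoff is stated in Theorem~\ref{thm_main}.

\paragraph{Our Techniques.}
We construct two graphs that look the same up to distance $r$ from every vertex. One has an almost
perfect matching, and the other has a tiny vertex cover. The task is to make them as small as possible.

A vertex holds $k$ long vectors of signs, which we call \emph{stages}. Consecutive stages are linked
by \emph{gates}. When we cross an edge, a gate may \emph{fire}, which lowers the sum of one stage and
raises the sum of the next. Every edge raises the sum of the first stage by a large amount. Hence,
unless one of its endpoints has a stage with an unusual sum, all the gates must fire. The two graphs
differ only in whether the last gate is present. Without it, the few unusual vertices cover all
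edges. With it, the edges on which all gates fire contain an almost perfect matching. To delay the
discovery of this difference, every sign carries a \emph{timer}, which needs $s$ steps to travel
between the two gates of its stage. The two graphs are then indistinguishable up to distance $r=ks$.

There are two contributions to the logarithm of the number of vertices. The timers contribute about
$r^2\log k\cdot(\log s)/k$, which is small once $k\approx\log r$. In addition, short closed walks
must not reveal the signs. We ensure this by unfolding the graph along a high-girth
\emph{skeleton}. The skeleton records only the \emph{label} of an edge, which lists the signs that the
gates may touch, and ignores the movement of the timers. The main difficulty is that writing down a
label takes about $r\log k\cdot\log s$ bits, and the factor $\log s$ would cancel the entire gain. We
therefore design the matching so that a vertex carries only $O(r\log k)$ bits of information about the
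label of its matching edge. A random list of $2^{O(r\log k)}$ labels then suffices, and the skeleton
has $2^{O(r^2\log k)}$ vertices. In total we obtain $(\log r)^{O(r^2)}$ vertices, compared to
$r^{O(r^2)}$ in \cite{KMW16}.

Several ingredients are borrowed. Passing to a high-girth cover is part of the argument of
\cite{KMW16}, and placing large dense pieces over a high-girth skeleton is a feature of \cite{KS26}.
Singling out a matching through the concentration of a linear statistic is an idea familiar from
constructions of Ruzsa--Szemer\'edi graphs \cite{FLN02,GKK12}. Our timers follow the non-reversible
Metropolis walk of \cite{Gus98,DHN00}, and the sampling of labels is a second-moment form of the
soft-covering argument from information theory \cite{Wyn75,HV93}. We prove the versions of these
tools that we need.

\subsection{More context and related models}

The KMW instances are locally tree-like, and on such graphs their bound cannot be improved. Indeed, a
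graph of girth more than $2r$ has arboricity $O(n^{1/r})$ by the Moore bound. Solomon's one-round
sparsifiers \cite{Sol18} reduce its maximum degree to $O(n^{1/r})$ at a constant loss in the ratio.
For $r=\lceil\sqrt{\log n/\log\log n}\,\rceil$, the algorithms of \cite{BCS17,BCGS17} then finish in
$O(r)$ rounds. Our theorem therefore shows that both problems are strictly harder on general graphs
than on trees or graphs of high girth.

The KMW bound is known to hold in the quantum-LOCAL and non-signaling models \cite{BCC25}, and so does
ours (Remark~\ref{rem_quantum}). Since a maximal matching is a $2$-approximate maximum matching, our
bound covers maximal matching in these models too. For classical algorithms, the maximal matching
bound of \cite{KS25} remains stronger.

\subsection{Open problems}

Our result decides whether the KMW bound is tight, but it does not determine the complexity of the two
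problems. The gap to the $O(\log n/\log^2\log n)$ upper bound of \cite{Dav26} is still nearly
quadratic, and either a $(\log n)^{1/2+\Omega(1)}$ lower bound or a $(\log n)^{1-\Omega(1)}$ upper
bound would be very interesting. A more modest goal is to reach $\Omega(\sqrt{\log n})$. In our
proof, the remaining triple logarithm comes from a union bound over the $k$ stages.

\section{Preliminaries}

We write $\log$ for the base-$2$ logarithm and $[m]$ for $\{1,\ldots,m\}$. For a graph $G$, let
$\nu(G)$ be the size of a maximum matching and $\tau(G)$ the size of a minimum vertex cover, so that
$\nu(G)\le\tau(G)$. The \emph{$r$-ball} of a vertex $v$ is the subgraph induced by the vertices within
distance $r$ of $v$, rooted at $v$. In a bipartite graph, it is the union of all walks of length at most
$r$ that start at $v$.

\subsection{Communication Model}

The vertices have distinct identifiers from $[n]$. Each vertex initially knows $n$, the maximum degree,
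its own identifier and those of its neighbors, and it may use both private and shared random bits.
After $t$ synchronous rounds, each vertex produces an output. For vertex cover, the output says
whether the vertex is in the cover. For matching, it names the partner of the vertex, if there is one.

\begin{definition}[Approximation]
An algorithm is an \emph{$\alpha$-approximation} if on every input, with probability at least $2/3$,
its outputs describe a matching of size at least $\nu(G)/\alpha$ (respectively, a vertex cover of
size at most $\alpha\cdot\tau(G)$).
\end{definition}

We use only the following property of the model, which holds because information travels one hop
per round.

\begin{fact}[Locality]\label{fact_locality}
Fix a $t$-round algorithm, $n$ and the maximum degree. The joint distribution of the outputs of a
vertex $v$ and its neighbors is determined by the $(t+2)$-ball of $v$ together with its identifiers.
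\end{fact}

\subsection{Graph theory and probability}

\begin{fact}[Skeletons]\label{fact_skeleton}
For all integers $D\ge4$ and $r\ge1$ there is a $D$-regular bipartite graph of girth more than $2r$,
with at most $2D^{2r+1}$ vertices, whose edges are partitioned into $D$ perfect matchings.
\end{fact}

\begin{proof}
By the theorem of Erd\H{o}s and Sachs \cite{ES63}, there is a $D$-regular graph of girth at least
$2r+1$ on at most $D^{2r+1}$ vertices. Its bipartite double cover has at least the same girth, and
every regular bipartite graph decomposes into perfect matchings.
\end{proof}

Given nonnegative weights on the edges of a graph, the \emph{load} of a vertex is the total weight of
its edges.

\begin{fact}\label{fact_fractional}
If a bipartite graph $G$ has nonnegative edge weights with total $\Phi$, then
$\nu(G)\ge\Phi-\sum_v\max\{0,\mathrm{load}(v)-1\}$.
\end{fact}

\begin{proof}
Go over the vertices, and whenever the current load of a vertex exceeds $1$, scale its edges down to
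load $1$. Loads never increase, so the weight lost at $v$ is at most its original excess. The result is
a fractional matching, and the fractional matching polytope of a bipartite graph is integral.
\end{proof}

\begin{fact}[Chernoff--Hoeffding bounds]\label{fact_chernoff}
If $S$ is a sum of $m$ independent uniform signs, then $\Pr[|S|\ge z]\le2e^{-z^2/(2m)}$ for all
$z>0$. If $Y$ is binomial with parameters $m$ and $p$, then $\Pr[Y<pm/2]\le e^{-pm/8}$.
\end{fact}

\section{A hard pair of graphs for $r$-round algorithms}\label{sec_construction}

Fix an integer $r\ge4$ and a real number $0<\delta\le1/100$, and set
\begin{equation}\label{eq_parameters}
k:=\lceil\log r\rceil,\qquad s:=\lceil r/k\rceil,\qquad
m:=\left\lceil288s^2\ln\frac{2k}{\delta}\right\rceil,\qquad
D:=\left\lceil10^4\,e^{10km/s}\right\rceil .
\end{equation}
Note that $2\le s\le r$ and $r\le ks\le2r$. The elements of $\cS:=[k]\times[m]$ are called
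\emph{slots}, and the slots in $\{i\}\times[m]$ form \emph{stage} $i$.

\paragraph{Timers and states.}
For $x\in\{0,1,\ldots,3s+1\}$ let
\[
h(x):=\big(\min\{x,\ s,\ 3s+1-x\}\big)^2 .
\]
A \emph{timer} is an element of $\cX:=\{(x,y):x\in[3s],\ y\in[h(x)]\}$, and $x$ is its
\emph{position}. (The coordinate $y$ only serves to give position $x$ the weight $h(x)$.) A timer is
\emph{at the front} if $x\le s$, and \emph{at the back} if $x\ge2s+1$. Let $W:=|\cX|$ and
$p:=s^2/(2W)$. Since $s^3\le W\le3s^3$, we have
\begin{equation}\label{eq_p}
\frac1{6s}\le p\le\frac1{2s},\qquad\text{and hence}\qquad
2k\,e^{-p^2m/8}\le2k\,e^{-m/(288s^2)}\le\delta .
\end{equation}
A \emph{state} $\omega=(\xi,\sigma)$ assigns a timer $\xi_a$ and a sign $\sigma_a$ to every slot $a$.
The set of states is $\Omega:=\cX^{\cS}\times\{-1,+1\}^{\cS}$.

\paragraph{Labels.}
A \emph{label} is a vector $g\in\{\fr,\bk,0\}^{\cS}$. For $i\in[k]$, let $F_i(g)$ and $B_i(g)$ be the
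sets of slots of stage $i$ on which $g$ equals $\fr$ and $\bk$, respectively. Put
$B_0(g)=F_{k+1}(g):=\emptyset$. The label is \emph{valid} if $|F_i(g)|\ge pm/2$ for every $i\in[k]$.
Two timer vectors $\xi,\xi'\in\cX^{\cS}$ are \emph{$g$-compatible} if for every slot $a$:
\begin{itemize}
\item the positions of $\xi_a$ and $\xi'_a$ differ by at most $1$;
\item if $g_a=\fr$ then both timers are at the front, and if $g_a=\bk$ then both are at the back.
\end{itemize}

\paragraph{Gates.}
A label $g$ defines $k+1$ operations on sign vectors. For $i\in\{0,\ldots,k\}$, \emph{gate $i$} reads
and changes only the slots of $B_i(g)\cup F_{i+1}(g)$, as follows.
\begin{itemize}
\item If all signs in $B_i(g)$ are $+1$ and all signs in $F_{i+1}(g)$ are $-1$, it negates all of
them. In this case we say that the gate \emph{fires}.
\item If all signs in $B_i(g)$ are $-1$ and all signs in $F_{i+1}(g)$ are $+1$, it also negates all
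of them.
\item Otherwise it does nothing.
\end{itemize}
Each gate is an involution, and different gates act on disjoint sets of slots. Let $\pi^{\yes}_g$ be
the map that applies gates $0,\ldots,k$, and let $\pi^{\no}_g$ be the map that applies only gates
$0,\ldots,k-1$. Both are involutions of $\{-1,+1\}^{\cS}$. The two graphs are defined in
Figure~\ref{fig_graphs}.

\begin{figure}[H]
\centering
\fbox{\begin{minipage}{0.95\textwidth}
\vspace{1ex}
\begin{center}\textbf{The graphs $G^{\yes}$ and $G^{\no}$}\end{center}
The construction depends on a list of labels $g_1,\ldots,g_D$, which is chosen in
Lemma~\ref{lem_matching}.
\begin{enumerate}
\item \textbf{Skeleton:} Let $K$ be the bipartite graph of Fact~\ref{fact_skeleton}, with degree $D$
and girth more than $2r$. We call its sides left and right. The edges of its $j$'th perfect matching
receive the label $g_j$.
\item \textbf{Vertices:} Both graphs have the vertex set $V(K)\times\Omega$.
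\item \textbf{Edges:} Let $*\in\{\yes,\no\}$, and let $ww'$ be an edge of $K$ with a \emph{valid}
label $g$, where $w$ is on the left. Join $(w,\xi,\sigma)$ to $(w',\xi',\sigma')$ in $G^*$ if
\begin{enumerate}[(a)]
\item $\xi$ and $\xi'$ are $g$-compatible,
\item $\sigma'=\pi^*_g(\sigma)$, and
\item $\sigma_a=-1$ for all $a\in F_1(g)$, that is, gate $0$ fires on $\sigma$.
\end{enumerate}
There are no other edges.
\end{enumerate}
\vspace{0.5ex}
\end{minipage}}
\caption{A pair of graphs that cannot be distinguished within distance $r$.}
\label{fig_graphs}
\end{figure}

\begin{remark}\label{rem_properties}
We record three properties of the construction.
\begin{enumerate}[(i)]
\item Both graphs are simple and bipartite. We write $N$ for their number of vertices, so each side
has $N/2$ vertices.
\item Given (b), condition (c) is equivalent to $\sigma'_a=+1$ for all $a\in F_1(g)$. Thus it can be
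checked at either endpoint.
\item There is an absolute constant $C\ge1$ with $N\le\big((\log r)/\delta\big)^{Cr^2}$. To see
this, write $\lambda:=\ln(2k/\delta)$. Then $m=O(\lambda s^2)$ and $\ln D=O(\lambda ks)=O(\lambda r)$.
Since $N\le2D^{2r+1}(6s^3)^{km}$ and $\log s\le k$,
\[
\ln N=O(r\ln D+km\log s)=O(\lambda r^2+\lambda k^2s^2)=O(\lambda r^2).
\]
\end{enumerate}
\end{remark}

\section{The lower bound}

Our goal is the following statement, in which $C$ is the constant of Remark~\ref{rem_properties}.

\begin{theorem}[Main Result]\label{thm_main}
Let $n\ge4$ and $\alpha\ge1$. Suppose that a $t$-round randomized algorithm is an
$\alpha$-approximation for maximum matching, or for minimum vertex cover, on $n$-vertex bipartite
graphs. Then
\[
\alpha>\frac{n^{1/(C(t+4)^2)}}{100\log(t+4)}
\qquad\text{and}\qquad
t+4\ \ge\ \sqrt{\frac{\log n}{C\log(100\,\alpha\log\log n)}}\ .
\]
In particular, $t=\Omega\big(\sqrt{\log n/\log\log\log n}\big)$ whenever
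$\alpha\le(\log\log n)^{O(1)}$.
\end{theorem}

We deduce it, at the end of the section, from a purely graph-theoretic result.

\begin{theorem}\label{thm_pair}
For all $r\ge4$ and $0<\delta\le1/100$, the labels $g_1,\ldots,g_D$ can be chosen so that:
\begin{enumerate}
\item every vertex has isomorphic $r$-balls in $G^{\yes}$ and in $G^{\no}$;
\item $\tau(G^{\no})\le\delta N$;
\item $\nu(G^{\yes})\ge0.48N$.
\end{enumerate}
\end{theorem}

Here is an outline. The first two properties hold for any list of labels. For the first, we follow the
same walk in both graphs. A disagreement between the signs is created only at gate $k$, and it affects
the existence of an edge only at gate $0$. The timers make it spend $s$ steps in each stage on its way.
For the second, every edge of $G^{\no}$ has a first gate that fails to fire, and the sum of the stage
just before this gate jumps. The third property takes the most work, because the timers must not obstruct
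the matching. We define a random step on states that preserves the uniform distribution exactly and in
which all gates fire, and then show that it survives the restriction to $D$ labels.

\begin{lemma}[Indistinguishability]\label{lem_balls}
For any list of labels, every vertex has isomorphic $r$-balls in $G^{\yes}$ and in $G^{\no}$.
\end{lemma}

\begin{proof}
Let $H$ be the graph on $V(K)\times\cX^{\cS}$ in which $(w,\xi)$ and $(w',\xi')$ are adjacent if $ww'$
is an edge of $K$ with a valid label $g$ and $\xi,\xi'$ are $g$-compatible. Forgetting the signs is a
homomorphism from each of $G^{\yes},G^{\no}$ to $H$.

Fix a vertex $v=(w_0,\xi^0,\sigma^0)$. Consider a walk
$(w_0,\xi^0),(w_1,\xi^1),\ldots,(w_\ell,\xi^\ell)$ in $H$ with $\ell\le r$, and let $g(q)$ be the
label of the edge $w_{q-1}w_q$. For $*\in\{\yes,\no\}$ define
\[
\sigma^{*,0}:=\sigma^0,\qquad\sigma^{*,q}:=\pi^*_{g(q)}(\sigma^{*,q-1}).
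\]
Call step $q$ \emph{open in $G^*$} if $\sigma^{*,q-1}$ is identically $-1$ on $F_1(g(q))$ when
$w_{q-1}$ is on the left, and identically $+1$ on $F_1(g(q))$ when $w_{q-1}$ is on the right. The maps
$\pi^*_g$ are involutions, so by Remark~\ref{rem_properties}(ii), the walk is the image of a walk from
$v$ in $G^*$ if and only if all its steps are open in $G^*$. In that case the signs along the walk in
$G^*$ are the $\sigma^{*,q}$.

For a slot $a$ of stage $i$ whose timer $\xi_a$ has position $x$, define its \emph{height} by
\[
\hgt_a(\xi):=(i-1)s+\min\{s,\ \max\{0,\ x-s\}\}.
\]
By compatibility, the height of a slot changes by at most $1$ along an edge of $H$. Moreover, if the
edge has label $g$, then all slots of gate $i$, namely $B_i(g)\cup F_{i+1}(g)$, have height exactly $is$
at both of its endpoints.

\begin{claim}\label{cl_height}
If $\sigma^{\yes,q}_a\ne\sigma^{\no,q}_a$, then $\hgt_a(\xi^q)\ge ks-q$.
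\end{claim}

\begin{proof}
We use induction on $q$. For $q=0$ there is no disagreement. Let $q\ge1$ and consider the gates of
$g(q)$. If $a$ belongs to no gate, then the signs of $a$ already disagreed at time $q-1$, and its height
has dropped by at most $1$. If $a$ belongs to gate $k$, then its height is $ks$. Finally, suppose that $a$
belongs to a gate $i<k$. This gate is applied in both graphs, so the signs of one of its slots disagreed
at time $q-1$. That slot had height $is$, so $\hgt_a(\xi^q)=is\ge ks-(q-1)$.
\end{proof}

For $q\le r\le ks$, the slots of $F_1(g(q))$ have height $0<ks-(q-1)$ in $\xi^{q-1}$. By
Claim~\ref{cl_height}, step $q$ is open in $G^{\yes}$ if and only if it is open in $G^{\no}$. Hence the
two $r$-balls of $v$ have the same image in $H$, with the same vertices and the same edges.

It remains to check that each ball is mapped injectively. Let $(w,\xi,\sigma)$ be the end of a walk
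from $v$ in $G^*$ of length at most $r$. In the corresponding walk in $K$, delete immediate reversals of an
edge until none are left. This does not change the composition of the maps $\pi^*_g$ along the walk,
since they are involutions. As $K$ has girth more than $2r$, the result is the unique path of length at
most $r$ from $w_0$ to $w$. So within the ball, $\sigma$ is determined by $w$. Both balls are therefore
isomorphic to their common image.
\end{proof}

\begin{lemma}[A small cover]\label{lem_cover}
For any list of labels, $\tau(G^{\no})\le\delta N$.
\end{lemma}

\begin{proof}
Let $S_i(\sigma)$ be the sum of the signs of stage $i$. Call a vertex $(w,\xi,\sigma)$ \emph{unusual}
if $|S_i(\sigma)|\ge pm/2$ for some $i\in[k]$. The signs of a uniformly random vertex are independent and
uniform. By Fact~\ref{fact_chernoff} and \eqref{eq_p}, the fraction of unusual vertices is at most
$2k\,e^{-p^2m/8}\le\delta$.

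Consider an edge of $G^{\no}$ with label $g$, and with signs $\sigma$ on the left and $\sigma'$ on the
right. Gate $0$ fires on $\sigma$, and gate $k$ is not applied. Let $i\in[k]$ be the least index such
that gate $i$ is not applied or does not fire. Since gate $i-1$ fires, every sign in $F_i(g)$ changes
from $-1$ to $+1$. The signs in $B_i(g)$ either stay the same or change from $-1$ to $+1$, and the other
signs of stage $i$ stay the same. As $g$ is valid,
\[
S_i(\sigma')-S_i(\sigma)\ \ge\ 2|F_i(g)|\ \ge\ pm .
\]
So at least one endpoint is unusual, and the unusual vertices form a vertex cover.
\end{proof}

We turn to the matching in $G^{\yes}$, starting with a single slot.

\begin{definition}[The random step]\label{def_step}
Let $U=((x,y),c)$ be uniform in $\cX\times\{-1,+1\}$. Define $U'=((x',y'),c')$ and a symbol
$L\in\{\fr,\bk,0\}$ as follows.
\begin{itemize}
\item With probability $\min\{1,\,h(x+c)/h(x)\}$ the slot \emph{moves}: $x'=x+c$, $c'=c$ and $L=0$.
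\item Otherwise it \emph{turns}: $x'=x$ and $c'=-c$, with $L=\fr$ if $c=-1$ and $L=\bk$ if $c=+1$.
\end{itemize}
In both cases $y'$ is a fresh uniform element of $[h(x')]$.
\end{definition}

Since $h(0)=h(3s+1)=0$, the position stays in $[3s]$. Also, $h(x-1)<h(x)$ exactly when $x\le s$, and
$h(x+1)<h(x)$ exactly when $x\ge2s+1$. So a sign changes from $-1$ to $+1$ only at the front, and from
$+1$ to $-1$ only at the back. The last part of the next lemma says that neither $U$ nor $U'$ reveals
much about $L$. This is the reason for spreading the turns over $s$ positions.

\begin{lemma}\label{lem_step}
The random step has the following properties.
\begin{enumerate}
\item $U'$ is uniform in $\cX\times\{-1,+1\}$.
\item $\Pr[L=\fr]=\Pr[L=\bk]=p$.
\item For both $V=U$ and $V=U'$,
\[
\sum_{z\in\{\fr,\bk,0\}}\frac{\E\big[\Pr[L=z\mid V]^2\big]}{\Pr[L=z]}\ \le\ 1+\frac{10}{s}.
\]
\end{enumerate}
\end{lemma}

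\begin{proof}
(1) Initially, position $x$ and sign $c$ have probability $h(x)/(2W)$. The step ends at $(x,c)$
either by a move from $(x-c,c)$ or by a turn from $(x,-c)$. These events have probabilities
\[
\frac{\min\{h(x-c),h(x)\}}{2W}\qquad\text{and}\qquad\frac{h(x)-\min\{h(x),h(x-c)\}}{2W},
\]
which add up to $h(x)/(2W)$. The coordinate $y'$ is uniform by definition.

(2) We have $\Pr[L=\fr]=\sum_{x=1}^{s}\big(h(x)-h(x-1)\big)/(2W)=s^2/(2W)=p$. The reflection
$(x,c)\mapsto(3s+1-x,-c)$ preserves the step and exchanges $\fr$ with $\bk$.

(3) The probability $\Pr[L=\fr\mid U]$ vanishes unless $U$ has sign $-1$ and a position $x\le s$, and then
it equals $(h(x)-h(x-1))/h(x)\le2/x$. By the calculation in (1), the same holds for $\Pr[L=\fr\mid U']$,
with sign $+1$ in place of $-1$. In both cases,
\[
\E\big[\Pr[L=\fr\mid V]^2\big]\ \le\ \sum_{x=1}^s\frac{x^2}{2W}\cdot\frac4{x^2}
\ =\ \frac{4s}{2W}\ =\ \frac{4p}{s}.
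\]
So the term $z=\fr$ is at most $4/s$, and by reflection so is the term $z=\bk$. The term $z=0$ is at most
$1/(1-2p)\le1/(1-1/s)\le1+2/s$, by \eqref{eq_p} and $s\ge2$.
\end{proof}

\begin{lemma}[A large matching]\label{lem_matching}
There is a list of labels $g_1,\ldots,g_D$ for which $\nu(G^{\yes})\ge0.48N$.
\end{lemma}

\begin{proof}
Perform the random step independently in all $km$ slots. This gives an initial state $A=(\xi,\sigma)$, a
final state $A'=(\xi',\sigma')$ and a label $\Lambda$. By Lemma~\ref{lem_step}, each of $A$ and $A'$ is
uniform in $\Omega$. Let $\mu$ be the distribution of $\Lambda$. It is a product distribution, and it
gives every label positive probability.

In every outcome, $\xi$ and $\xi'$ are $\Lambda$-compatible. Furthermore, $\sigma$ is $-1$ on every
$F_i(\Lambda)$ and $+1$ on every $B_i(\Lambda)$, and $\sigma'$ is obtained by negating exactly these signs.
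Thus all the gates of $\Lambda$ fire on $\sigma$, and $\sigma'=\pi^{\yes}_\Lambda(\sigma)$. In other words,
\begin{equation}\label{eq_support}
\text{$A$ and $A'$ always satisfy conditions (a)--(c) of Figure~\ref{fig_graphs} for $*=\yes$ and $g=\Lambda$.}
\end{equation}

\emph{Choosing the labels.} For a state $\omega$ and a label $g$, let
\[
Z(\omega,g):=|\Omega|\cdot\Pr[A=\omega\mid\Lambda=g]=\frac{\Pr[\Lambda=g\mid A=\omega]}{\mu(g)},
\]
and define $Z'(\omega,g)$ in the same way from $A'$. For every $\omega$ we have
$\E_{g\sim\mu}[Z(\omega,g)]=1$. For a uniform $\omega$, the independence of the slots and
Lemma~\ref{lem_step}(3) give
\begin{equation}\label{eq_second_moment}
\E_{\omega}\ \E_{g\sim\mu}\big[Z(\omega,g)^2\big]
=\E_\omega\sum_g\frac{\Pr[\Lambda=g\mid A=\omega]^2}{\mu(g)}
\le\Big(1+\frac{10}s\Big)^{km}\le10^{-4}D .
\end{equation}
Draw $g_1,\ldots,g_D$ independently from $\mu$, and put
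\[
\bar Z(\omega):=\frac1D\sum_{j=1}^DZ(\omega,g_j),\qquad\eta:=\E_\omega\big|\bar Z(\omega)-1\big| .
\]
For fixed $\omega$, the variable $\bar Z(\omega)$ is an average of $D$ independent variables of mean $1$.
By \eqref{eq_second_moment}, its variance, averaged over $\omega$, is at most $10^{-4}$. The
Cauchy--Schwarz inequality gives $\E[\eta]\le0.01$. Define $\bar Z'$ and $\eta'$ from $Z'$ in the same
way. The same argument gives $\E[\eta']\le0.01$.

Let $\beta$ be the fraction of indices $j$ for which $g_j$ is not valid. Under $\mu$, each $|F_i(g)|$ is
binomial with parameters $m$ and $p$. By Fact~\ref{fact_chernoff} and \eqref{eq_p},
$\E[\beta]\le k\,e^{-pm/8}\le k\,e^{-p^2m/8}\le0.01$. We may therefore fix a list with
\[
\eta+\eta'+\beta\le0.03 .
\]

\emph{Building the matching.} Let $ww'$ be an edge of $K$ with $w$ on the left and with a valid label
$g_j$. Give the pair of vertices $(w,\omega),(w',\omega')$ the weight
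\[
\frac{|\Omega|}{D}\cdot\Pr[A=\omega,\ A'=\omega'\mid\Lambda=g_j].
\]
By \eqref{eq_support}, only edges of $G^{\yes}$ receive positive weight. Each edge of $K$ with a valid
label contributes weight $|\Omega|/D$, and there are $(1-\beta)D\,|V(K)|/2$ such edges. So the total weight
is $(1-\beta)N/2$. Every vertex of $K$ meets each of the $D$ perfect matchings once. Hence a left vertex
$(w,\omega)$ has load at most $\bar Z(\omega)$, and a right vertex $(w',\omega')$ has load at most
$\bar Z'(\omega')$. By Fact~\ref{fact_fractional},
\[
\nu(G^{\yes})\ \ge\ (1-\beta-\eta-\eta')\cdot\frac N2\ \ge\ 0.48N . \qedhere
\]
\end{proof}

Lemmas~\ref{lem_balls}, \ref{lem_cover} and \ref{lem_matching} together prove Theorem~\ref{thm_pair}. It
remains to pass from graphs to algorithms.

\begin{proof}[Proof of Theorem~\ref{thm_main}]
Take the graphs of Theorem~\ref{thm_pair} with $r:=t+4$ and $\delta:=1/(100\alpha)$. We claim that $N>n$.

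Suppose otherwise. Add $n-N$ isolated vertices to both graphs, and assign the identifiers by a uniformly
random bijection with $[n]$. The two graphs have the same maximum degree, since their balls are
isomorphic. For every vertex $v$, the $(t+2)$-ball of $v$ with its identifiers has the same distribution in
both graphs. By Fact~\ref{fact_locality}, so do the outputs of $v$ and its neighbors.

For matching, let $M$ be the set of edges whose endpoints name each other. This is always a matching, and
it is the output whenever the algorithm succeeds. Each vertex is covered by $M$ with the same probability in
both graphs, so $\E|M|$ is the same in both. In $G^{\no}$ we have $\E|M|\le\delta N=0.01N/\alpha$. In
$G^{\yes}$ we have $\E|M|\ge\frac23\cdot0.48N/\alpha$, a contradiction.

For vertex cover, let $Q$ consist of those among the $N$ original vertices that either join the output or
have a neighbor that does not. This is always a vertex cover. If the output is a vertex cover, then $Q$ is
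contained in it. As before, $\E|Q|$ is the same in both graphs. In $G^{\yes}$ we have
$\E|Q|\ge\nu(G^{\yes})\ge0.48N$. In $G^{\no}$ we have $\E|Q|\le\alpha\delta N+N/3<0.35N$, again a
contradiction.

Thus, by Remark~\ref{rem_properties}(iii),
\[
n\ <\ N\ \le\ (100\,\alpha\log r)^{Cr^2},
\]
which is the first inequality of the theorem. If $r\ge\log n$, the second inequality is immediate.
Otherwise $\log r\le\log\log n$, and taking logarithms above gives
$\log n\le Cr^2\log(100\,\alpha\log\log n)$, as required.
\end{proof}

\begin{remark}\label{rem_quantum}
The algorithm entered the proof only through Fact~\ref{fact_locality}. That fact is a special case of
the defining property of non-signaling outcomes of locality $t$, and these include the outputs of
$t$-round quantum-LOCAL algorithms (see \cite{BCC25}). Theorem~\ref{thm_main} therefore holds in both of
these models.
\end{remark}

\end{document}
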